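\documentclass[11pt, letterpaper]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bs}{\backslash}
\newcommand{\ol}{\overline}
\newcommand{\new}{\mathrm{new}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\diag}{diag}
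\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title[Spectral reciprocity for $\GL(2n)\times\GL(n)$]{Spectral reciprocity for $\GL(2n)\times\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the first moment of the central values $L(1/2,\Pi\times\sigma)$, where $\Pi$ is a fixed cuspidal representation of $\GL(2n)$ and $\sigma$ varies over the spectrum of $\GL(n)$. We identify this moment with the Hecke integral of an automorphic function on $\GL(2)$, and deduce a reciprocity formula in every rank and over every number field. This answers a question of Jana and Nunes. Over $\QQ$ we then evaluate the moment, normalized by root numbers, in the level aspect. For primitive central character we obtain nearly square-root cancellation. For trivial central character we obtain an asymptotic formula whose leading coefficient is a period of $\Pi$, which for $n=3$ is the Ginzburg--Rallis period.
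\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of what is known about central values of automorphic $L$-functions comes from averaging them in families. For families on $\GL(2)$, the standard tool is the Kuznetsov formula combined with Voronoi summation. In higher rank the geometric side of the Kuznetsov formula is much harder to control, and one looks for identities that avoid it. In this paper we obtain such identities for the Rankin--Selberg $L$-functions $L(s,\Pi\times\sigma)$, where $\Pi$ is a fixed cuspidal representation of $\GL(2n)$, $n\geq2$, and $\sigma$ varies on $\GL(n)$.

A \emph{spectral reciprocity formula} is an exact identity between moments of $L$-functions in two families. The subject goes back to Kuznetsov and Motohashi; see \cite{Mot, MV, BLM, BK, Nun, Kwan} for a sample of the literature.

For $\GL(2n)\times\GL(n)$, the known cases are distinguished by the way the $L$-function factors. When $\Pi$ is an isobaric sum with summands of ranks $n+1$ and $n-1$, reciprocity formulas were proved by Blomer and Khan \cite{BK} and Nunes \cite{Nun} for $n=2$, and by Jana and Nunes \cite{JN} and Miao \cite{Miao} in higher rank. Two equal summands of rank $n$ correspond to the second moment on $\GL(n)\times\GL(n)$. This moment was studied by Jana \cite{Jana}, and was recently related to $L$-values on $\GL(2)$ by Dobrowolski, Jana and Nunes \cite{DJN}. All of these arguments use the factorization.

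For cuspidal $\Pi$ there is no factorization to use. Blomer, Li and Miller \cite{BLM} found a reciprocity formula for $n=2$, over $\QQ$ and at level one, by applying the Kuznetsov formula, a balanced Voronoi formula, and the Kuznetsov formula in reverse. Jana and Nunes \cite[\S1.6.1]{JN} asked whether there is a reciprocity formula for cuspidal $\Pi$ on $\GL(2n)$ in general. We show that there is, and we use it to evaluate the moment in the level aspect.

\subsection{The connection to Fourier coefficients}

Let $F$ be a number field, let $S$ be a large finite set of places, and let $\omega$ be the central character of $\Pi$. The moment in question is
\[
\cM(\chi,W)=\int\frac{\Lambda(1/2,\Pi\times\sigma)}{\cL(\sigma)}\,h(\sigma;W)\,d\sigma .
\]
Here $\sigma$ runs over the generic spectrum of $\GL(n)$ with central character $\chi$, unramified outside $S$. The function $\Lambda$ is the completed $L$-function, and $\cL(\sigma)$ is the usual harmonic weight. The weight $h$ is determined by a vector $W=\bigotimes_{v\in S}W_v$ in the Whittaker model of $\Pi$ at $S$. Precise definitions are in Section~\ref{ss.moment}.

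Let $U$ be the unipotent radical of a parabolic subgroup of $\GL(2n)$ of type $(2,\dots,2)$. It has a character $\psi_U$, given by the sum of the traces of the superdiagonal blocks, which is fixed by a diagonally embedded copy of $\GL(2)$. For $\varphi\in\Pi$, the Fourier coefficient
\[
\Phi(g)=\int_{U(F)\bs U(\A)}\varphi(ug)\,\ol{\psi_U}(u)\,du
\]
is therefore an automorphic function on $\GL(2)$. Our first result says that the moment is its Hecke integral.

\begin{theorem}[Theorem \ref{t.reciprocity}]\label{t.intro1}
To every $W$ one can attach, place by place, a cusp form $\varphi\in\Pi$ and a vector $\check W=\bigotimes_{v\in S}\check W_v$ such that
\[
\cM(\chi,W)=\int_{F^\times\bs\A^\times}\Phi\begin{pmatrix}t&\\&1\end{pmatrix}\chi(t)\,d^\times t=\cM(\chi^{-1}\omega^{-1},\check W)
\]
for all unitary Hecke characters $\chi$ unramified outside $S$.
\end{theorem}

The second equality comes from the Weyl element of $\GL(2)$. The first is proved by root exchange, in the sense of Ginzburg, Rallis and Soudry \cite[\S7.1]{GRS}; a general framework for such comparisons of Fourier coefficients is given in \cite{GGS}. The point here is that the moment is a Fourier coefficient attached to the nilpotent orbit $(n,n)$, and that the exchange can be made compatible with the mirabolic subgroup of $\GL(2)$.

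\subsection{The level aspect}

Now let $F=\QQ$, and let $\chi$ and $\omega$ have finite order. For an integer $q>1$ prime to $S$, put
\[
\cM_q(\chi,W)=\int\varepsilon_q(\sigma)^{-n}\,\frac{\Lambda(1/2,\Pi\times\sigma)}{\cL(\sigma)}\,h(\sigma;W)\,d\sigma,
\]
where $\sigma$ has central character $\chi$ and conductor exactly $q$ outside $S$, and $\varepsilon_q(\sigma)$ is the product of its root numbers at the primes dividing $q$. Up to a constant, $\varepsilon_q(\sigma)^n$ is a square root of the root number of $\Pi\times\sigma$ at $q$, so the $L$-values are normalized as in Hardy's $Z$-function.

\begin{theorem}[Theorem \ref{t.primitive}]\label{t.intro2}
Suppose that $\chi$ has conductor $q$ outside $S$. Then
\[
\cM_q(\chi,W)=\cM_q(\chi^{-1}\omega^{-1},\check W).
\]
Moreover, $\cM_q(\chi,W)$ is given by an exact formula in terms of the values $L(1/2,\tau\otimes\chi)$, with $\tau$ on $\GL(2)$ of bounded level, and
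\[
\cM_q(\chi,W)\ll_{W,\epsilon}q^{n/2-25/256+\epsilon}.
\]
\end{theorem}

The expected size of the family is $q^{n-1}$, and the convexity bound for a \emph{single} $L$-value is $q^{n/2+\epsilon}$. The Lindel\"of hypothesis for $\GL(2)\times\GL(1)$ would give the square-root bound $q^{(n-1)/2+\epsilon}$.

\subsection{An asymptotic formula for trivial central character}

When $\chi$ and $\omega$ are trivial, the constant function on $\PGL(2)$ produces a main term. Let $\mu$ be the mean value of $\Phi$ on $\PGL_2(\QQ)\bs\PGL_2(\A)$.

\begin{theorem}[Theorem \ref{t.trivial} and Proposition \ref{p.existence}]\label{t.intro3}
Suppose that $\omega=1$. There is a constant $B$ such that, for primes $p\notin S$,
\[
\cM_p(1,W)=p^{n/2}\,(2\mu\log p+B)+O_W\bigl(p^{n/2-n/(4n^2+1)}\bigr).
\]
For every $n\geq 2$ there are infinitely many $\Pi$ for which $W$ can be chosen so that $\mu\neq0$ and only cuspidal $\sigma$ contribute.
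\end{theorem}

For $n=2$ the number $\mu$ is the Shalika period, which detects a pole of the exterior square $L$-function \cite{JS}. For $n=3$ it is the period that Ginzburg and Rallis \cite{GR} introduced in connection with the central value $L(1/2,\Pi,\wedge^3)$. None of our theorems assumes the Ramanujan conjecture.

In Section~\ref{s.reciprocity} we define the moment and prove Theorem~\ref{t.intro1}. In Section~\ref{s.level} we compute the local weights at the primes dividing $q$, and then deduce Theorems~\ref{t.intro2} and~\ref{t.intro3} from the spectral theory of $\GL(2)$.

\section{Reciprocity over number fields}\label{s.reciprocity}

In this section we write the moment as a unipotent period of a cusp form on $\GL(2n)$. We then compare this period with the function $\Phi$, in a form that will be needed again in Section~\ref{s.level}.

\subsection{The spectral moment}\label{ss.moment}

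Let $F$ be a number field with adele ring $\A$, and let $\psi$ be a nontrivial character of $F\bs\A$. Write $[H]=H(F)\bs H(\A)$. Let $G_m=\GL_m$, let $N_m$ be its upper triangular unipotent subgroup, and put $\psi(u)=\psi(\sum_i u_{i,i+1})$ for $u\in N_m(\A)$. Each $F_v$ carries the self-dual measure. Unipotent groups carry the resulting product measures, so that their adelic quotients have volume one. At finite places $G_m(\mathcal O_v)$ has volume one.

Fix $n\geq2$ and a unitary cuspidal representation $\Pi$ of $G_{2n}(\A)$ with central character $\omega$. All vectors are smooth. Let $S$ be a finite set of places, containing the archimedean ones, outside which $\Pi$ and $\psi$ are unramified. A \emph{test vector} is a tensor $W=\bigotimes_{v\in S}W_v$ with $W_v$ in the Whittaker model $\cW(\Pi_v,\psi_v)$. We write $\varphi_W\in\Pi$ for the cusp form whose Whittaker function is $W\otimes\bigotimes_{v\notin S}W_v^\circ$, where $W_v^\circ$ is spherical and $W_v^\circ(1)=1$.

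Let $\sigma_v$ be an irreducible unitary generic representation of $G_n(F_v)$. By \cite{Ber, Bar}, the norm
\[
\|W'\|^2=\int_{N_{n-1}(F_v)\bs G_{n-1}(F_v)}|W'(\diag(g,1))|^2\,dg
\]
on $\cW(\sigma_v,\ol\psi_v)$ is invariant. The Rankin--Selberg integral is
\[
\Psi(s,W_v,W')=\int_{N_n(F_v)\bs G_n(F_v)}W_v(\diag(g,I_n))\,W'(g)\,|\det g|^{s-n/2}\,dg .
\]
The quotient $\Psi^*=\Psi/L(s,\Pi_v\times\sigma_v)$ is entire in $s$ and continuous in the two vectors \cite{JPSS83, Jac09}. Summing over an orthonormal basis of $K$-finite vectors, we define
\[
h_v(\sigma_v;W_v)=\sum_{W'}\Psi^*(1/2,W_v,W')\,\ol{W'(1)},\qquad h(\sigma;W)=\prod_{v\in S}h_v(\sigma_v;W_v).
\]
By equivariance, $\Psi^*(1/2,W_v,\cdot)$ is a smooth vector in the dual of $\sigma_v$. Hence the sum converges and does not depend on the basis.

For a unitary Hecke character $\chi$, let $d\sigma$ be the measure in the Langlands decomposition of $L^2([G_n],\chi)$. It is the counting measure on the cuspidal spectrum. A vector $f$ in an induced representation $\sigma$ is identified with its Eisenstein series, and $W_f$ denotes its $\ol\psi$-Whittaker function. We call $\sigma$ \emph{generic} if $f\mapsto W_f$ is nonzero. Such a $\sigma$ is an isobaric sum of unitary cuspidal representations, so $\Lambda(s,\Pi\times\sigma)$ is entire. The harmonic weight $\cL(\sigma)>0$ is defined by
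\begin{equation}\label{e.harmonic}
\|f\|^2=\cL(\sigma)\prod_{v\in S}\|W'_v\|^2\qquad\text{if}\qquad W_f=\bigotimes_{v\in S}W'_v\otimes\bigotimes_{v\notin S}W_v^{\new},
\end{equation}
where $W_v^{\new}$ is the newvector of $\sigma_v$ with $W_v^{\new}(1)=1$. For cuspidal $\sigma$ it is a fixed multiple of $\operatorname{Res}_{s=1}L^S(s,\sigma\times\tilde\sigma)$, up to Euler factors at the ramified places outside $S$. This setup follows \cite{MV, JN}.

\begin{definition}
For $\chi$ unramified outside $S$, define
\[
\cM(\chi,W)=\int\frac{\Lambda(1/2,\Pi\times\sigma)}{\cL(\sigma)}\,h(\sigma;W)\,d\sigma,
\]
where $\sigma$ runs over the generic spectrum with central character $\chi$, unramified outside $S$.
\end{definition}

\begin{remark}
By the theory of the Kirillov model (see \cite[\S3]{JN} for references), $W_v(\diag(g,I_n))$ can be any function in $C_c^\infty(N_n(F_v)\bs G_n(F_v),\psi_v)$. Thus the weight multiplying $L^S(1/2,\Pi\times\sigma)/\cL(\sigma)$ can be any spectral weight that comes from a factorizable, smooth, compactly supported test function in the Kuznetsov formula.
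\end{remark}

\subsection{Two unipotent periods}

We write elements of $G_{2n}$ as $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ with $n\times n$ blocks, and define
\begin{align*}
U&=\{A,D\in N_n,\ B\text{ and }C\text{ strictly upper triangular}\},\\
V&=\{A,D\in N_n,\ C=0,\ \text{the first column of }B\text{ is zero}\}.
\end{align*}
The formula $\psi(A)\psi(D)$ defines characters $\psi_U$ and $\psi_V$ of these groups. Put
\[
\iota\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}aI_n&bI_n\\cI_n&dI_n\end{pmatrix},\quad
\ba(t)=\begin{pmatrix}t&\\&1\end{pmatrix},\quad
\bn(b)=\begin{pmatrix}1&b\\&1\end{pmatrix},\quad
w=\begin{pmatrix}&1\\1&\end{pmatrix},
\]
and $d_t=\iota(\ba(t))$. After interlacing the two sets of coordinates, $U$ becomes the group described in the introduction. In particular $\iota(G_2)$ normalizes $U$ and fixes $\psi_U$, so
\[
\Phi_W(g)=\int_{[U]}\varphi_W(u\,\iota(g))\,\ol{\psi_U}(u)\,du
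\]
is a function on $[G_2]$ with central character $\omega$.

Let $V_0\subset V$ be the subgroup $A=I_n$. It is the unipotent radical of the standard parabolic of type $(n+1,1,\dots,1)$. For $\varphi\in\Pi$, $g\in G_n(\A)$ and $t\in\A^\times$, put
\begin{align*}
P\varphi(g)&=|\det g|^{-(n-1)/2}\int_{[V_0]}\varphi(v\diag(g,I_n))\,\ol{\psi_V}(v)\,dv,\\
\cF_t(\varphi)&=\int_{[N_n]}P\varphi(tu)\,\ol\psi(u)\,du=|t|^{-n(n-1)/2}\int_{[V]}\varphi(vd_t)\,\ol{\psi_V}(v)\,dv .
\end{align*}

\begin{lemma}\label{l.decay}
The function $\Phi_W$ is rapidly decreasing on $[G_2]$ modulo the center. The function $P\varphi$ is rapidly decreasing on $[G_n]$, including along the center. The same holds for all their derivatives.
\end{lemma}

\begin{proof}
Let $z$ be a Pl\"ucker vector of a subspace of $F^{2n}$ of dimension $0<d<2n$, with vectors written as rows. By reduction theory and the rapid decay of cusp forms,
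\[
\varphi(x)\ll_N\bigl(\|zx\|\,|\det x|^{-d/2n}\bigr)^N\qquad\text{for all }N>0 .
\]
The last basis vector is fixed by $U$. This gives $\Phi_W(\bn(b)\ba(t)k)\ll|t|^{-N/2}$ for $k$ in a compact set.

Now let $g$ lie in a Siegel set of $G_n(\A)$, with last diagonal coordinate $a_n$. The group $V_0$ preserves the span of the last $n$ basis vectors, the span of all but the $(n+1)$st, and the span of the last $n+1$. These three subspaces bound $\varphi(v\diag(g,I_n))$ by arbitrary positive powers of
\[
|\det g|^{-1},\qquad|\det g|,\qquad|a_n|\,|\det g|^{-(n+1)/2n}.
\]
This proves the claim for $P\varphi$. For derivatives, replace $\varphi$ by its derivatives.
\end{proof}

\begin{proposition}\label{p.spectral}
The integral $\cM(\chi,W)$ converges absolutely, and
\[
\cM(\chi,W)=\int_{F^\times\bs\A^\times}\cF_t(\varphi_W)\,\chi(t)\,d^\times t .
\]
\end{proposition}

\begin{proof}
Let $\varphi=\varphi_W$. By Lemma~\ref{l.decay}, the function $g\mapsto\int P\varphi(tg)\chi(t)\,d^\times t$ and all its derivatives are square integrable modulo the center. The spectral expansion of such a function converges absolutely and locally uniformly (see \cite[\S2]{MV}). In our case it reads
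\[
\int_{F^\times\bs\A^\times}P\varphi(tg)\,\chi(t)\,d^\times t=\int\sum_{f}\Bigl(\int_{[G_n]}P\varphi\cdot f\Bigr)\,\ol{f(g)}\,d\sigma,
\]
where $\sigma$ has central character $\chi$, and $f$ runs over an orthonormal basis of the vectors in $\sigma$ that are spherical outside $S$. Integrating over $[N_n]$ against $\ol\psi$ replaces $\ol{f(g)}$ by $\ol{W_f(1)}$, so only generic $\sigma$ remain.

The integral $\int_{[G_n]}P\varphi\cdot f\,|\det|^{s-1/2}$ is the global Rankin--Selberg integral \cite{Cog}. It is entire by Lemma~\ref{l.decay}. For large $\operatorname{Re}s$ it unfolds to the product of the local integrals, since $\varphi$ is cuspidal and $f$ has moderate growth. For $f$ as in \eqref{e.harmonic}, its value at $s=1/2$ is therefore
\[
\Lambda(1/2,\Pi\times\sigma)\prod_{v\in S}\Psi^*(1/2,W_v,W'_v).
\]
Choosing a basis of pure tensors and using \eqref{e.harmonic} gives the result.
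\end{proof}

\subsection{Exchanging roots}

We label the coordinates of $F^{2n}$ by $1,\dots,n,1',\dots,n'$, and write $E_{z,z'}$ for the matrix units. For $1\leq k\leq n$ put
\[
X_k=\sum_{i\leq k}E_{i,i'},\qquad \nu_k(b)=1+bX_k .
\]
Thus $\nu_n(b)=\iota(\bn(b))$.

\begin{definition}
A test vector $W^\sharp$ \emph{matches} a test vector $W$ if
\begin{equation}\label{e.match}
\Phi_{W^\sharp}(\ba(t)\bn(b))=\cF_t\bigl(\Pi(\nu_1(b))\varphi_W\bigr)\qquad\text{for all }t\in\A^\times,\ b\in\A .
\end{equation}
\end{definition}

To construct matching vectors we pass from $V$ to $U$ one root at a time. For $1\leq k<j\leq n$, and for $(k,j)=(n,n)$, arrange the labels in the $n$ \emph{levels}
\begin{gather*}
\{1,1'\},\ \dots,\ \{k-1,(k-1)'\},\ \{k,\dots,j,\,k'\},\\
\{j+1,\dots,n,\,(k+1)'\},\ \{(k+2)'\},\ \dots,\ \{n'\}.
\end{gather*}
Write $z\prec z'$ if $z$ is in an earlier level than $z'$, or if both are unprimed and $z<z'$. This is a partial order. Let $\mathfrak r_{k,j}$ be the span of the $E_{z,z'}$ with $z\prec z'$, and let $R_{k,j}=1+\mathfrak r_{k,j}$. Then
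\[
R_{1,n}=V,\qquad R_{n,n}=U .
\]
If $z\prec z'$ is a covering relation, the entry in position $(z,z')$ is an additive homomorphism on $R_{k,j}$. The relations $i\prec i+1$ and $i'\prec(i+1)'$ are covering relations. Hence $\psi(A)\psi(D)$ is a character of $[R_{k,j}]$, which we denote by $\psi$.

\begin{lemma}\label{l.normalize}
The elements $d_t$ and $\nu_k(b)$ normalize $R_{k,j}$ and fix $\psi$.
\end{lemma}

\begin{proof}
This is clear for $d_t$. For $i\leq k$, the labels $i$ and $i'$ lie in the same level, in which $i$ is minimal and $i'$ is maximal. So $X_k\mathfrak r_{k,j}$ and $\mathfrak r_{k,j}X_k$ are contained in $\mathfrak r_{k,j}$. Conjugation by $\nu_k(b)$ sends $r\in\mathfrak r_{k,j}$ to
\[
r+b(X_kr-rX_k)-b^2X_krX_k\in\mathfrak r_{k,j}.
\]
The last term lies in the block $B$. The middle term changes the sum of the superdiagonal entries of $A$ and $D$ by
\[
b\sum_{i\leq\min(k,n-1)}r_{i',i+1}-b\sum_{i\leq k-1}r_{i',i+1}.
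\]
This is zero if $k=n$. If $k<n$ it equals $b\,r_{k',k+1}$, which is zero because $k'$ and $k+1$ lie in the same level.
\end{proof}

Fix $k<j$, and let $R^-=R_{k,j}$ and $\nu^-=\nu_k$. Moving the label $j$ to the next level gives
\[
(R^+,\nu^+)=\begin{cases}(R_{k,j-1},\ \nu_k)&\text{if }j>k+1,\\(R_{k+1,n},\ \nu_{k+1})&\text{if }j=k+1.\end{cases}
\]
This move removes the covering relation $j\prec(k+1)'$, adds the covering relation $k'\prec j$, and changes nothing else. So $R^0=R^-\cap R^+$ is normal in both groups. It has complement $\{y(\eta)\}$ in $R^-$ and complement $\{x(\xi)\}$ in $R^+$, where
\[
y(\eta)=1+\eta E_{j,(k+1)'},\qquad x(\xi)=1+\xi E_{k',j}.
\]
The character $\psi$ is trivial on both complements. Multiplying matrices gives
\begin{align}
x(\xi)y(\eta)&=(1+\xi\eta E_{k',(k+1)'})\,y(\eta)x(\xi),\label{e.comm1}\\
\nu_k(b)x(\xi)&=(1+b\xi E_{k,j})\,x(\xi)\nu_k(b).\label{e.comm2}
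\end{align}
For $*\in\{-,0,+\}$, put $\varphi^*(g)=\int_{[R^*]}\varphi(rg)\ol\psi(r)\,dr$. The case $b=0$ of the next lemma is the root exchange of \cite[\S7.1]{GRS}.

\begin{lemma}\label{l.step}
For $\varphi\in\Pi$, $t\in\A^\times$ and $b\in\A$ we have
\[
\varphi^+(\nu^+(b)d_t)=|t|^{-1}\int_\A\varphi^-(\nu^-(b)\,d_t\,x(\xi))\,d\xi .
\]
\end{lemma}

\begin{proof}
The function $\varphi^0$ is left invariant under $x(F)$ and $y(F)$. By \eqref{e.comm1}, for $\xi\in F$,
\[
\varphi^-(x(\xi)g)=\int_{F\bs\A}\varphi^0(y(\eta)g)\,\psi(-\xi\eta)\,d\eta .
\]
Fourier inversion gives $\varphi^0(g)=\sum_{\xi\in F}\varphi^-(x(\xi)g)$. Since $\varphi^0$ is smooth, the sum converges absolutely and locally uniformly. Integrating over $x(F\bs\A)$, we obtain
\[
\varphi^+(g)=\int_\A\varphi^-(x(\xi)g)\,d\xi .
\]

We claim that $\varphi^-(x(\xi)\nu^+(b)g)=\varphi^-(\nu^-(b)x(\xi)g)$. If $j>k+1$, this follows from \eqref{e.comm2}, as $\psi$ is trivial on $1+b\xi E_{k,j}$. If $j=k+1$, then $\nu^+(b)=y(b)\nu_k(b)$. In this case \eqref{e.comm1} and \eqref{e.comm2} show that both sides equal $\psi(b\xi)\varphi^-(x(\xi)\nu_k(b)g)$. The lemma follows on taking $g=d_t$ and using $x(\xi)d_t=d_t\,x(t\xi)$.
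\end{proof}

\begin{proposition}\label{p.match}
For every test vector $W^\sharp$ there is a test vector $W$ that it matches, and every test vector $W$ is matched by some $W^\sharp$. In both directions the new vector is constructed place by place, using only the action of $G_{2n}(F_v)$ on $\Pi_v$.
\end{proposition}

\begin{proof}
Consider one step $(R^-,R^+)$ and a test vector $\bigotimes_v W_v$, with cusp form $\varphi$. At each place we can write $W_v$ as a finite sum
\[
W_v=\sum_i\int_{F_v}\varrho_i(\eta)\,\Pi_v(y(\eta))W_{v,i}\,d\eta,\qquad\varrho_i\in C_c^\infty(F_v).
\]
This is clear at finite places, and is the Dixmier--Malliavin theorem \cite{DM} at infinite places. With $\hat\varrho(\xi)=\int\varrho(\eta)\psi_v(\xi\eta)\,d\eta$, put
\[
W_v^\flat=\sum_i\int_{F_v}\hat\varrho_i(\xi)\,\Pi_v(x(\xi))W_{v,i}\,d\xi .
\]
The integrals converge in $\Pi_v$, because $\hat\varrho_i$ is a Schwartz function and $\Pi_v$ has moderate growth. We record a special case.
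\begin{itemize}
\item[$(*)$] Suppose $v$ is finite and $W_v$ is fixed by $y(\mathfrak a)$ and $x(\mathfrak a^\perp)$, where $\mathfrak a$ is a fractional ideal and $\mathfrak a^\perp$ is its dual with respect to $\psi_v$. Then we may take $W_v^\flat=\vol(\mathfrak a^\perp)W_v$.
\end{itemize}
In particular the spherical vectors outside $S$ are unchanged. Let $\varphi^\flat$ be the cusp form attached to $\bigotimes_v W_v^\flat$.

Let $\ell$ be a continuous $(R^-(\A),\psi)$-equivariant functional on $\Pi$. By \eqref{e.comm1} we have $\ell\circ\Pi(x(\xi)y(\eta))=\psi(\xi\eta)\,\ell\circ\Pi(x(\xi))$, and therefore
\[
\int_\A\ell\bigl(\Pi(x(\xi))\varphi\bigr)\,d\xi=\ell(\varphi^\flat).
\]
By Lemma~\ref{l.normalize} this applies to $\ell(\varphi)=\varphi^-(\nu^-(b)d_t)$. Lemma~\ref{l.step} then gives
\[
\varphi^+(\nu^+(b)d_t)=|t|^{-1}(\varphi^\flat)^-(\nu^-(b)d_t)\qquad\text{for all }t,b.
\]
There are $n(n-1)/2$ steps between $U$ and $V$. Starting from $W^\sharp$ and composing them gives \eqref{e.match}, since $d_t\nu_k(b)=\nu_k(tb)d_t$.

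For the other direction, each step can be reversed. Given $W_v^\flat$, write it as a finite sum of vectors $\int\varrho'_i(\xi)\Pi_v(x(\xi))W_{v,i}\,d\xi$ with $\varrho'_i\in C_c^\infty(F_v)$. Choose Schwartz functions $\varrho_i$ with $\hat\varrho_i=\varrho'_i$, and define $W_v$ by the first displayed formula. The computation above applies without change.
\end{proof}

\subsection{The proof of the reciprocity formula}

Given a test vector $W$, we make two choices using Proposition~\ref{p.match}. We choose $W^\sharp$ that matches $W$. We then choose $\check W$ that is matched by $\bigotimes_{v\in S}\Pi_v(\iota(w))W_v^\sharp$. Put
\[
\Phi=\Phi_{W^\sharp},\qquad\check\Phi(g)=\Phi(gw),\qquad\check\chi=\chi^{-1}\omega^{-1}.
\]
Since $\iota(w)$ fixes the spherical vectors outside $S$, the pair $(\check\Phi,\check W)$ satisfies \eqref{e.match}, just as the pair $(\Phi,W)$ does.

\begin{theorem}\label{t.reciprocity}
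For every unitary Hecke character $\chi$ unramified outside $S$,
\[
\cM(\chi,W)=\int_{F^\times\bs\A^\times}\Phi(\ba(t))\,\chi(t)\,d^\times t=\cM(\check\chi,\check W).
\]
\end{theorem}

\begin{proof}
The first equality follows from Proposition~\ref{p.spectral} and \eqref{e.match} with $b=0$. In the same way, $\cM(\check\chi,\check W)=\int\check\Phi(\ba(t))\check\chi(t)\,d^\times t$. Since $w\in G_2(F)$,
\[
\check\Phi(\ba(t))=\Phi(w\ba(t)w)=\omega(t)\,\Phi(\ba(t^{-1})).
\]
Now replace $t$ by $t^{-1}$.
\end{proof}

\begin{remark}
The transform $W_v\mapsto\check W_v$ does not depend on $\chi$, and at a finite place it is a finite linear combination of translations. In \cite{BLM} the archimedean transform for $n=2$ is given by a hypergeometric kernel acting on the spectral weights. We do not compute such a kernel here.
\end{remark}

\begin{remark}
The orbit $(n,n)$, together with a torus symmetry that extends to a group of type $A_1$, also appears in $U(n)$ gauge theory with $2n$ flavors \cite{GW}. The proofs do not rely on this analogy.
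\end{remark}

\section{The level aspect}\label{s.level}

We now use the parameter $b$ in \eqref{e.match}. Translating a Hecke integral by $\bn(1/q)$ is the standard way to detect twists by characters of conductor $q$ \cite{Ven, MV}. We will see that on $\GL(n)$ the same translation selects the representations of conductor $q$.

Throughout this section $F=\QQ$, and $\chi$ and $\omega$ have finite order. We identify $\QQ^\times\bs\A^\times$ with $\RR_{>0}\times\hat\ZZ^\times$, where the measure is $dy/y$ times the probability measure. We write $\zeta_p(s)=(1-p^{-s})^{-1}$.

\subsection{The moment of level $q$}

Let $q>1$ be an integer prime to $S$, and put $\varepsilon_q(\sigma)=\prod_{p\mid q}\varepsilon(1/2,\sigma_p,\psi_p)$.

\begin{definition}
Define
\[
\cM_q(\chi,W)=\int\varepsilon_q(\sigma)^{-n}\,\frac{\Lambda(1/2,\Pi\times\sigma)}{\cL(\sigma)}\,h(\sigma;W)\,d\sigma,
\]
where $\sigma$ runs over the generic spectrum with central character $\chi$ and conductor exactly $q$ outside $S$.
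\end{definition}

Let $b_q$ be the adele equal to $1/q$ at the primes dividing $q$ and to $0$ elsewhere. For $\chi$ unramified outside $S$ and $q$, put
\[
\cI_q(\chi,\Phi)=\int_{\QQ^\times\bs\A^\times}\Phi(\ba(t)\bn(b_q))\,\chi(t)\,d^\times t .
\]
Apply \eqref{e.match}, and then Proposition~\ref{p.spectral} with $S$ enlarged by the primes dividing $q$. We obtain the absolutely convergent expansion
\begin{equation}\label{e.levelq}
\cI_q(\chi,\Phi)=\int\frac{\Lambda(1/2,\Pi\times\sigma)}{\cL(\sigma)}\,h(\sigma;W)\prod_{p\mid q}H_p(\sigma_p)\,d\sigma
\end{equation}
over the generic $\sigma$ with central character $\chi$ that are unramified outside $S$ and $q$. Here
\[
H_p(\sigma_p)=\|W_p^{\new}\|^2\;h_p(\sigma_p;W_{p,q}),\qquad W_{p,q}=\Pi_p(\nu_1(1/q))W_p^\circ .
\]
The factor $\|W_p^{\new}\|^2$ compensates for the change in \eqref{e.harmonic} when $S$ is enlarged.

\subsection{The local weights}\label{ss.local}

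Fix a prime $p$ with $p^c\,\|\,q$ and $c\geq1$. In this subsection $\sigma$ is an irreducible unitary generic representation of $G_n(\QQ_p)$, with central character $\chi_p$ and conductor exponent $a(\sigma)$. We identify it with $\cW(\sigma,\ol\psi_p)$. Unipotent translates similar to $W_{p,q}$ are used as Rankin--Selberg test vectors in \cite{BKL}.

Let $K=G_n(\ZZ_p)$. Let $K_1\subset K$ be the subgroup with last row congruent to $(0,\dots,0,1)$ modulo $p^c$. Let $K_1'\subset K$ be the subgroup with first column congruent to ${}^t(1,0,\dots,0)$ modulo $p^c$. Write $p^\lambda=\diag(p^{\lambda_1},\dots,p^{\lambda_n})$, let $\delta$ be the modular character of the Borel subgroup, and put
\[
W'[\lambda]=\delta^{-1/2}(p^\lambda)\,W'(p^\lambda)\qquad(W'\in\sigma).
\]
Let $\alpha=(\alpha_1,\dots,\alpha_{2n})$ be the Satake parameters of $\Pi_p$, and write $L(s,\sigma)=\prod_i(1-\beta_ip^{-s})^{-1}$.

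We recall the theory of newvectors \cite{JPSS81, Mat}. The space $\sigma^{K_1}$ is zero if $a(\sigma)>c$, and is spanned by $W^{\new}$ if $a(\sigma)=c$. For partitions with $\lambda_n=0$ we have $W^{\new}[\lambda]=s_\lambda(\beta)$, where $s_\lambda$ is the Schur polynomial. If $\sigma$ is ramified, there are at most $n-1$ parameters $\beta_i$. If $\sigma$ is unramified, the formula holds for all partitions with at most $n$ parts.

Let $w_n$ be the antidiagonal permutation matrix, and put
\[
W'^{\dagger}(g)=\ol{W'(w_n\,{}^tg^{-1}w_n)}.
\]
Since $\sigma$ is unitary, this is an antilinear involution of $\sigma$. It interchanges $\sigma^{K_1}$ and $\sigma^{K_1'}$. It carries the invariant norm to an invariant norm, and so multiplies it by a positive constant. Being an involution, it is an isometry.

\begin{lemma}\label{l.expand}
For $W'\in\sigma$ and $m\geq0$, put $W'_m=\int_K\psi_p(p^mk_{n1}/q)\,\sigma(k)W'\,dk$. Then, for large $\operatorname{Re}s$,
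\begin{equation}\label{e.expand}
\Psi(s,W_{p,q},W')=\sum_{\lambda_1\geq\dots\geq\lambda_n\geq0}s_\lambda(\alpha)\,p^{-|\lambda|s}\;W'_{\lambda_n}[\lambda].
\end{equation}
The vector $W'_m$ depends only on the projection of $W'$ to $\sigma^{K_1'}$. It is fixed by the analogue of $K_1$ of level $p^{\max(c-m,0)}$.
\end{lemma}

\begin{proof}
Moving $\nu_1(1/q)$ to the left gives
\[
W_{p,q}(\diag(g,I_n))=\psi_p(g_{n1}/q)\,W_p^\circ(\diag(g,I_n)).
\]
By the formula for the spherical Whittaker function, $W_p^\circ(\diag(p^\lambda,I_n))$ equals $\delta^{1/2}(p^\lambda)p^{-n|\lambda|/2}s_\lambda(\alpha)$ if $\lambda$ is a partition, and vanishes otherwise. The Iwasawa decomposition now gives \eqref{e.expand}. The last two statements follow from the right and left invariance of the function $k\mapsto\psi_p(p^mk_{n1}/q)$.
\end{proof}

It follows that the sum defining $h_p(\sigma;W_{p,q})$ can be restricted to an orthonormal basis of $\sigma^{K_1'}$.

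\begin{proposition}\label{p.new}
If $a(\sigma)>c$, then $H_p(\sigma)=0$. If $a(\sigma)=c$, then
\[
H_p(\sigma)=\chi_p(\pm q)\,\zeta_p(n)\,p^{-cn/2}\,\varepsilon(1/2,\sigma,\psi_p)^{-n},
\]
where the sign depends only on $n$.
\end{proposition}

\begin{proof}
In the first case $\sigma^{K_1'}=0$. In the second case $\sigma^{K_1'}$ is spanned by $W'=(W^{\new})^\dagger$, which satisfies $W'(1)=1$ and $\|W'\|=\|W^{\new}\|$. By Lemma~\ref{l.expand}, $W'_m=0$ for $m\geq1$, and $W'_0=\kappa W^{\new}$ for some scalar $\kappa$. By \eqref{e.expand} and the Cauchy identity,
\[
\Psi(s,W_{p,q},W')=\kappa\,L(s,\Pi_p\times\sigma).
\]
Hence $H_p(\sigma)=\kappa$.

The scalar $\kappa$ does not depend on $\Pi_p$, and we compute it on $\GL(n)\times\GL(n)$. Let $W^{\mathbf 1}$ be the normalized spherical $\psi_p$-Whittaker function on $G_n(\QQ_p)$ with Satake parameters $(1,\dots,1)$. Let $\phi(z)=\psi_p(z_1/q)\mathbf 1_{\ZZ_p^n}(z)$, and put
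\[
Z(s)=\int_{N_n\bs G_n}W^{\mathbf 1}(g)\,W'(g)\,\phi((0,\dots,0,1)g)\,|\det g|^s\,dg .
\]
This integral is given by the right side of \eqref{e.expand}, with $\alpha$ replaced by the $n$-tuple $(1,\dots,1)$. So $Z(s)=\kappa L(s,\sigma)^n$.

The dual integral $\tilde Z$ is obtained by composing both Whittaker functions with $g\mapsto w_n{}^tg^{-1}$ and replacing $\phi$ by its Fourier transform. The latter is the characteristic function of $(-1/q,0,\dots,0)+\ZZ_p^n$. Substitute $g\mapsto-q^{-1}gw_n$. The condition on $g$ becomes that its last row is congruent to $(0,\dots,0,1)$ modulo $p^c$, and the dual of $W'$ becomes $\chi_p(-q)\ol{W^{\new}}$. By the Cauchy identity again,
\[
\tilde Z(1-s)=\chi_p(-q)\,p^{cn(1-s)}\vol(K_1)\,L(1-s,\tilde\sigma)^n .
\]
The local functional equation \cite[Theorem 2.7]{JPSS83} states that
\[
\frac{\tilde Z(1-s)}{L(1-s,\tilde\sigma)^n}=\chi_p(\pm1)\,\varepsilon(s,\sigma,\psi_p)^n\,\frac{Z(s)}{L(s,\sigma)^n},
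\]
with a sign depending only on $n$. Since $\vol(K_1)=\zeta_p(n)p^{-cn}$, setting $s=1/2$ gives the result.
\end{proof}

For trivial central character we also need a bound for the oldforms. Put $\vartheta=1/2-1/(4n^2+1)$. By \cite{LRS}, the Satake parameters of $\Pi_p$ and of the unramified local components in \eqref{e.levelq} satisfy
\begin{equation}\label{e.lrs}
|\alpha_i|^{\pm1}\leq p^\vartheta,\qquad|\beta_i|^{\pm1}\leq p^\vartheta .
\end{equation}

\begin{proposition}\label{p.old}
Suppose that $c=1$, that $\sigma$ is unramified, and that \eqref{e.lrs} holds. Then $H_p(\sigma)\ll_np^{n\vartheta-n/2}$.
\end{proposition}

\begin{proof}
We first describe $\sigma^{K_1}$. Let $z=(z_1,\dots,z_{n-1})$, and let $e_i$ denote the elementary symmetric polynomials. By Reeder's description of oldforms \cite{Ree}, for each $Y\in\sigma^{K_1}$ there are scalars $d_i(Y)$ such that
\begin{equation}\label{e.reeder}
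\sum_{\lambda_n=0}Y[\lambda]\,s_\lambda(z)=\frac{\sum_{i=0}^{n-1}(-1)^id_i(Y)\,e_i(z)}{\prod_{j,l}(1-\beta_jz_l)} .
\end{equation}
Indeed, the numerator is a symmetric polynomial, and the $\GL(n)\times\GL(n-1)$ functional equation bounds its degree in each variable by one.

We have $\|Y\|^2=\sum_{\lambda_n=0}|Y[\lambda]|^2p^{-|\lambda|}$. By the orthogonality of Schur polynomials, this is the mean square of \eqref{e.reeder} when $p^{1/2}z$ is the spectrum of a Haar distributed element of $U(n-1)$. There the denominator is bounded above and below, by \eqref{e.lrs}. Therefore
\begin{equation}\label{e.norm}
\|Y\|^2\asymp_n\sum_i|d_i(Y)|^2p^{-i}.
\end{equation}
In particular $\|W^{\new}\|\asymp1$, and $|Y(1)|=|d_0(Y)|\ll\|Y\|$.

Let $W'\in\sigma^{K_1'}$ be the vector that represents evaluation at $1$ on this space. Then $h_p(\sigma;W_{p,q})=\Psi^*(1/2,W_{p,q},W')$. Applying the involution $\dagger$ to the previous estimate shows that $\|W'\|\ll1$. For $m\geq1$, the vector $W'_m$ is the projection of $W'$ to $\sigma^K$. So $W'_m=\kappa'W^{\new}$ with $\kappa'\ll1$ independent of $m$.

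Next we bound $W'_0$. Let $Y\in\sigma^{K_1}$. For $k\in K$, the vector $\sigma(k)W'$ depends only on the first column $\mathbf x$ of $k$ modulo $p$. The vector $\sigma(k)Y$ depends only on the last row $\mathbf y$ of $k^{-1}$ modulo $p$. Denoting them by $W'_{\mathbf x}$ and $Y_{\mathbf y}$, we have
\[
\langle W'_0,Y\rangle=\frac1{(p^n-1)^2}\sum_{\mathbf x,\mathbf y\neq0}\psi_p(\mathbf y\mathbf x/q)\,\langle W'_{\mathbf x},Y_{\mathbf y}\rangle .
\]
By the Plancherel formula on $\mathbb F_p^n$, this is at most $p^{n/2}(p^n-1)^{-1}\|W'\|\|Y\|$ in absolute value. Hence $\|W'_0\|\ll p^{-n/2}$, and \eqref{e.norm} gives
\begin{equation}\label{e.di}
d_i(W'_0)\ll p^{(i-n)/2}.
\end{equation}

Let $E(X)=\prod_j(1-\alpha_jp^{-s}X)$, and let $\sum_{i<n}r_iX^i$ be its remainder modulo $\prod_j(X-\beta_j)$. We claim that any coefficients $Y[\lambda]$ of the form \eqref{e.reeder} satisfy
\begin{equation}\label{e.remainder}
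\sum_{\lambda_n=0}s_\lambda(\alpha)\,p^{-|\lambda|s}\,Y[\lambda]=L(s,\Pi_p\times\sigma)\sum_id_i\,r_i .
\end{equation}
If $d_i=\beta_j^i$ for all $i$, then $Y[\lambda]$ is the Schur polynomial in the parameters other than $\beta_j$, and both sides equal $L(s,\Pi_p\times\sigma)E(\beta_j)$. When the $\beta_j$ are distinct, these $n$ choices span all vectors $(d_i)$. The general case follows because the coefficient of each power of $p^{-s}$ is a polynomial in $\beta$.

Apply \eqref{e.remainder} to $W'_0$, and to $W^{\new}$, for which $(d_i)=(1,0,\dots,0)$. Then \eqref{e.expand} becomes
\[
\Psi^*(s,W_{p,q},W')=\kappa'(1-r_0)+\sum_{i=0}^{n-1}d_i(W'_0)\,r_i .
\]
It remains to estimate the $r_i$ at $s=1/2$. Since $|e_{2n}(\alpha)|=1$, the coefficient of $X^k$ in $E$ is $O(p^{\min(k,2n-k)\vartheta-k/2})$. For $k\geq n$, the coefficient of $X^i$ in the remainder of $X^k$ is a homogeneous polynomial in $\beta$ of degree $k-i$. When $i=0$ it is divisible by $e_n(\beta)$, which has absolute value one. Summing over $k$, we find
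\[
r_0-1\ll p^{n\vartheta-n/2},\qquad p^{i/2}r_i\ll p^{i\vartheta}+p^{(2n-i)\vartheta-(n-i)/2}\ll p^{n\vartheta}.
\]
Together with \eqref{e.di}, this proves the proposition.
\end{proof}

\subsection{Primitive central characters}

Write $\chi_S$ for the restriction of $\chi$ to $\QQ_S^\times=\prod_{v\in S}\QQ_v^\times$, and $C(\tau)$ for the analytic conductor of $\tau$.

\begin{theorem}\label{t.primitive}
Suppose that $\chi$ has conductor $q>1$ outside $S$.
\begin{enumerate}
\item We have $\cM_q(\chi,W)=\cM_q(\check\chi,\check W)$.
\item We have
\[
\cM_q(\chi,W)=\rho(\chi)\,q^{(n-1)/2}\int L^S(1/2,\tau\otimes\chi)\,c_W(\tau,\chi_S)\,d\tau,
\]
where $|\rho(\chi)|=\prod_{p\mid q}\zeta_p(1)/\zeta_p(n)$. The integral runs over the generic spectrum of $\GL(2)$ with central character $\omega$, unramified outside $S$. The coefficients $c_W(\tau,\chi_S)$ are given by \eqref{e.coefficient}. For every $N$, the integral $\int|c_W(\tau,\chi_S)|\,C(\tau)^N\,d\tau$ is bounded independently of $\chi$.
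\item We have $\cM_q(\chi,W)\ll_{W,\epsilon}q^{n/2-25/256+\epsilon}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The conductor of a representation is divisible by that of its central character. So in \eqref{e.levelq} we have $a(\sigma_p)\geq c$ whenever $p^c\,\|\,q$, and Proposition~\ref{p.new} gives
\begin{equation}\label{e.exact}
\cI_q(\chi,\Phi)=q^{-n/2}\prod_{p\mid q}\chi_p(\pm q)\zeta_p(n)\cdot\cM_q(\chi,W).
\end{equation}
The same identity holds for $\check\chi$, $\check\Phi$ and $\check W$.

For (1), let $\bq$ be the idele equal to $q$ at the primes dividing $q$ and to $1$ elsewhere. At such a prime,
\[
w\,\bn(1/q)\,w=q^{-1}\,\ba(q^2)\,\bn(1/q)\begin{pmatrix}0&-1\\1&q\end{pmatrix},
\]
and the last matrix lies in $G_2(\ZZ_p)$. Using the left invariance of $\Phi$ under $w$, we get
\[
\Phi(\ba(t)\bn(b_q))=\omega(t\bq^{-1})\,\check\Phi(\ba(t^{-1}\bq^2)\bn(b_q)).
\]
Hence $\cI_q(\chi,\Phi)=(\omega\chi^2)(\bq)\,\cI_q(\check\chi,\check\Phi)$. Now $\omega\chi^2\check\chi=\chi$, and $\check\chi_p(-1)=\chi_p(-1)$ for $p\mid q$. So (1) follows from \eqref{e.exact}.

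For (2), let $\Phi_N$ be the constant term of $\Phi$. The function $\Phi_N(\ba(t)\bn(b_q))=\Phi_N(\ba(t))$ is invariant under $\ZZ_p^\times$ for $p\mid q$, so its integral against $\chi$ over $\hat\ZZ^\times$ vanishes. For large $\operatorname{Re}s$, the entire function $\cI_q(\chi|\cdot|^s,\Phi)$ therefore unfolds to an integral over $\A^\times$ of the $\psi$-Whittaker function of $\Phi$.

Expand $\Phi$ spectrally. In each $\tau$ we use an orthonormal basis $\{f\}$ of weight vectors in the subspace fixed by a level subgroup of $\Phi$. Let $W^\psi_f$ be the $\psi$-Whittaker function of $f$. At $p\mid q$ only the units contribute to the local integral, because $\chi_p$ has conductor $p^c$. We obtain
\begin{equation}\label{e.unfold}
\cI_q(\chi|\cdot|^s,\Phi)=G(\chi)\int L^S(\tfrac12+s,\tau\otimes\chi)\sum_f\langle\Phi,f\rangle\,Z_S(s,f)\,d\tau,
\end{equation}
where
\[
G(\chi)=\prod_{p\mid q}\int_{\ZZ_p^\times}\psi_p(u/q)\chi_p(u)\,d^\times u,\qquad Z_S(s,f)=\int_{\QQ_S^\times}W^\psi_f(\ba(t))\,\chi(t)|t|^s\,d^\times t .
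\]
The Gauss sum satisfies $|G(\chi)|=q^{-1/2}\prod_{p\mid q}\zeta_p(1)$.

By the standard bounds for Whittaker functions \cite[\S\S2.2, 3.2]{MV}, the integral $Z_S(s,f)$ converges absolutely for $\operatorname{Re}s\geq0$. In vertical strips it is bounded polynomially in $C(\tau)$ and the weight of $f$, uniformly in $\chi$. By Lemma~\ref{l.decay}, the coefficients $\langle\Phi,f\rangle$ are absolutely integrable against any such polynomial. The $L$-functions in \eqref{e.unfold} satisfy the convexity bound. They are entire, even for Eisenstein $\tau$, since $\chi$ is ramified at $q$ and $\tau$ is not. So \eqref{e.unfold} remains valid at $s=0$. By \eqref{e.exact}, this proves (2) with
\begin{equation}\label{e.coefficient}
c_W(\tau,\chi_S)=\sum_f\langle\Phi,f\rangle\,Z_S(0,f).
\end{equation}

For (3), note that \eqref{e.coefficient} vanishes unless the conductor of $\chi$ at $S$ is bounded in terms of $W$. Blomer, Harcos and Michel \cite{BHM} proved that, for cuspidal $\tau$ of any level and central character,
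\[
L(1/2,\tau\otimes\chi)\ll C(\tau)^{O(1)}q^{1/2-25/256+\epsilon}.
\]
For Eisenstein $\tau$ the same bound follows from \cite{Bur}. Inserting it in (2) gives (3).
\end{proof}

\subsection{Trivial central character}

Suppose now that $\omega=1$, and put
\[
\mu=\frac1{\vol([\PGL_2])}\int_{[\PGL_2]}\Phi(g)\,dg .
\]

\begin{theorem}\label{t.trivial}
There is a constant $B$, given by \eqref{e.B}, such that for primes $p\notin S$,
\[
\cM_p(1,W)=p^{n/2}\,(2\mu\log p+B)+O_W\bigl(p^{n/2-n/(4n^2+1)}\bigr).
\]
\end{theorem}

\begin{proof}
Take $q=p$ and $\chi=1$ in \eqref{e.levelq}. The representations unramified at $p$ are controlled by Proposition~\ref{p.old} and the absolute convergence of $\cM(1,W)$. With Proposition~\ref{p.new} this gives
\begin{equation}\label{e.withold}
\cM_p(1,W)=\zeta_p(n)^{-1}p^{n/2}\,\cI_p(1,\Phi)+O(p^{n\vartheta}).
\end{equation}

Let $T_p$ be the Hecke operator
\[
T_p\Phi(g)=\sum_{u\bmod p}\Phi(g\,\ba(p)\bn(u/p))+\Phi(g\,\ba(1/p)),
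\]
with the matrices placed at $p$. Since $\Phi$ is right invariant under $\ba(\ZZ_p^\times)$, all the terms with $u\neq0$ have the same Hecke integral. Thus
\begin{equation}\label{e.hecke}
\int_{\QQ^\times\bs\A^\times}T_p\Phi(\ba(t))\,d^\times t=(p-1)\,\cI_p(1,\Phi)+2\cM(1,W).
\end{equation}

Let $\Theta$ be the average of $\Phi+\check\Phi$ over right translation by $\ba(\hat\ZZ^\times)$. Using $w$ to fold the range $|t|<1$ onto $|t|>1$, we see that the left side of \eqref{e.hecke} is
\[
\int_1^\infty T_p\Theta(\ba(y))\,\frac{dy}y .
\]
A quadratic Hecke character that is trivial on $\hat\ZZ^\times$ is trivial. So $\Theta=2\mu+\Theta_0$, where $\Theta_0$ is orthogonal to all one-dimensional representations. On the space of such functions, $T_p$ has norm at most $2p^{1/2+7/64}$ by the bound of Kim and Sarnak \cite{Kim}.

For a smooth function $Y$ on $[\PGL_2]$ of fixed level, the Sobolev inequality and integration by parts along the horocycle give
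\[
(Y-Y_N)(\ba(y))\ll y^{-1}\mathcal S(Y)\qquad(y\geq1),
\]
where $\mathcal S$ is an archimedean $L^2$-Sobolev norm. We apply this to $Y=T_p\Theta_0$. As $T_p$ commutes with derivatives, replacing $T_p\Theta$ by its constant term costs $O(p^{1/2+7/64})$.

Put $c(y)=\Theta_N(\ba(y))$. Then
\[
(T_p\Theta)_N(\ba(y))=p\,c(y/p)+c(py).
\]
The function $c$ decays rapidly as $y\to\infty$. As $y\to0$ we have $c(y)=2\mu+O(y^{1/2})$, as in \cite{Sar}. Indeed, $c(y)-2\mu$ is an absolutely convergent integral of constant terms of unitary Eisenstein series, and these are combinations of $y^{1/2\pm ir}$ with $r$ real. Therefore
\[
\int_1^\infty(T_p\Theta)_N(\ba(y))\,\frac{dy}y=p\int_{1/p}^\infty c(y)\,\frac{dy}y+O(1)=p\,(2\mu\log p+B)+O(p^{1/2}),
\]
where
\begin{equation}\label{e.B}
B=\int_0^1(c(y)-2\mu)\,\frac{dy}y+\int_1^\infty c(y)\,\frac{dy}y .
\end{equation}
By \eqref{e.hecke}, $\cI_p(1,\Phi)=2\mu\log p+B+O(p^{-25/64})$. The theorem follows from \eqref{e.withold}, since $n/(4n^2+1)<25/64$.
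\end{proof}

\begin{remark}
Under the Ramanujan conjecture, both $\vartheta$ and $7/64$ can be replaced by $0$ in the proof. The error term then becomes $O(p^{(n-1)/2})$.
\end{remark}

\subsection{The leading coefficient}

It remains to show that the term $p^{n/2}\log p$ occurs in every rank, and that it occurs in a purely cuspidal family. We use Poincar\'e series, following the method of Prasad and Schulze-Pillot \cite{PSP}.

Fix distinct primes $p_1,p_2$, and let $S=\{\infty,p_1,p_2\}$. Choose $\psi$ unramified outside $S$, with $\psi_p$ trivial on $p\ZZ_p$ but not on $\ZZ_p$ for $p=p_1,p_2$. For these two primes and $m\geq2$, let $\mathrm{Iw}_m\subset G_m(\ZZ_p)$ be the group of matrices that are upper triangular unipotent modulo $p$. It has the affine generic character
\[
\theta_m(k)=\psi_p(k_{12}+\dots+k_{m-1,m}+p^{-1}k_{m1}).
\]
An irreducible representation of $G_m(\QQ_p)$ that contains $\theta_m$ or $\ol{\theta_m}$ is supercuspidal \cite{GRe, KL}.

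\begin{proposition}\label{p.existence}
There exist a cuspidal representation $\Pi$ of $\PGL_{2n}(\A)$, unramified outside $S$ and supercuspidal at $p_1$, and a test vector $W^\sharp$ matching a test vector $W$, such that $\mu\neq0$ and $h(\sigma;W)=0$ for all noncuspidal $\sigma$.
\end{proposition}

\begin{proof}
Let $G=\PGL_{2n}$, and let $H\cong\PGL_2\ltimes U$ be the image of $\iota(G_2)U$ in $G$. It has the character $\psi_H(\iota(g)u)=\psi_U(u)$. Up to a positive constant, $\mu$ is the period of $\varphi_{W^\sharp}$ over $[H]$ against $\ol{\psi_H}$.

We choose a compact open subgroup $J_p$ and a character $\theta_{(p)}$ of it at each prime.
\begin{itemize}
\item At $p_1$ we take $\mathrm{Iw}_{2n}$ and $\theta_{2n}$.
\item At $p_2$ we take the group of block matrices with $A$, $D$, $1+B$ and $1+C$ in $\mathrm{Iw}_n$, and the character $\theta_n(A)\theta_n(D)$.
\item Elsewhere we take $G_{2n}(\ZZ_p)$ and the trivial character.
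\end{itemize}
These characters are trivial on the scalars in $J_p$, so we may view them on the images of the $J_p$ in $G(\QQ_p)$.

We check that $\theta_{(p)}=\psi_H$ on $J_p\cap H(\QQ_p)$. This is clear outside $S$. Let $p\in\{p_1,p_2\}$, and let $\iota(g)u\in J_p$ have blocks $A,B,C,D$. All four blocks are upper triangular, so their $(n,1)$ entries vanish. Let $m_i$ be the $2\times2$ matrix formed by their $(i,i+1)$ entries. Then
\[
\theta_{(p)}(\iota(g)u)=\psi_p\Bigl(\sum_i\tr m_i\Bigr),\qquad\psi_H(\iota(g)u)=\psi_p\Bigl(\sum_i\tr(g^{-1}m_i)\Bigr).
\]
At $p_1$, both $g$ and $m_i$ are upper triangular modulo $p$, and $g$ is unipotent modulo $p$. At $p_2$, we have $g\equiv1\pmod p$. In both cases the traces agree modulo $p$.

Let $f=f_\infty\otimes\bigotimes_p\theta_{(p)}\mathbf 1_{J_p}$, where $f_\infty\geq0$ is a smooth bump function at the identity of $G(\RR)$. Put $\varphi_f(g)=\sum_{\gamma\in G(\QQ)}f(\gamma g)$. Since $H$ has no nontrivial algebraic characters, Chevalley's theorem shows that it is the stabilizer of a vector $v_0$ in a rational representation of $G$. Suppose that $f(\gamma h)\neq0$ for some $h\in H(\A)$. Then $\gamma v_0$ lies in a fixed lattice, and is close to $v_0$ at the real place. If the support of $f_\infty$ is small, this forces $\gamma\in H(\QQ)$. Hence
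\[
\int_{[H]}\varphi_f\,\ol{\psi_H}=\int_{H(\A)}f\,\ol{\psi_H}.
\]
The finite places contribute a positive volume to the right side. The real place contributes a number with positive real part, again because the support is small. So the period of $\varphi_f$ is nonzero.

The function $\varphi_f$ is smooth and compactly supported on $[G]$, and transforms by $\theta_{2n}$ at $p_1$. The Eisenstein and residual spectra have no supercuspidal local components, so $\varphi_f$ is cuspidal. Its spectral expansion converges in every $L^2$-Sobolev norm. It therefore converges uniformly, because on cuspidal functions of fixed level such a norm dominates the supremum \cite[\S2]{MV}. Since $[H]$ has finite volume, the projection of $\varphi_f$ to some cuspidal $\Pi$ has nonzero period. This projection is a finite sum of pure tensors that transform by $\theta_{(p)}$ under $J_p$ for all $p$. One of them has nonzero period, and we take it to be $\varphi_{W^\sharp}$.

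Finally we apply Proposition~\ref{p.match} to $W^\sharp$. At $p=p_2$, in every step, the groups $y(p\ZZ_p)$ and $x(\ZZ_p)$ lie in the kernel of $\theta_{(p)}$. The ideals $p\ZZ_p$ and $\ZZ_p$ are dual with respect to $\psi_p$. By $(*)$ we may take $W_p$ to be a positive multiple of $W_p^\sharp$. Then $g\mapsto W_p(\diag(g,I_n))$ transforms by $\theta_n$ under $\mathrm{Iw}_n$. So $h_p(\sigma_p;W_p)$ vanishes unless $\sigma_p$ contains $\ol{\theta_n}$. In that case $\sigma_p$ is supercuspidal, and $\sigma$ is cuspidal.
\end{proof}

Varying $p_1$ gives infinitely many representations $\Pi$, which completes the proof of Theorem~\ref{t.intro3}.

\begin{remark}
Let $\Pi$ be as in Proposition~\ref{p.existence}. Theorem~\ref{t.trivial} shows that for \emph{every} sufficiently large prime $p$ there is a cuspidal representation $\sigma$ of $\PGL_n(\A)$, of conductor exactly $p$ outside $S$, with $\Lambda(1/2,\Pi\times\sigma)\neq0$.
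\end{remark}

\end{document}
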